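\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\M}{\overline{M}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}

\title[Contractions of the moduli space of curves]
{Contractions of the moduli space of curves: Reduction to genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $D=a\lambda-\sum b_i\delta_i$ be a nef divisor on $\M_g$ in
characteristic zero, with $b_i\ne0$ for $i\ge1$. We prove that $D$ is
semiample if and only if its restriction to the flag locus $\M_{0,g}$ is
semiample. It follows that every extremal ray of the Mori cone of $\M_g$ can
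be contracted for $5\le g\le19$, and that every nef divisor is semiample for
$g=5,7,11$. The sections we need are Poincar\'e series for Koebe groups. An
appendix gives the local analytic criterion for semiampleness that we apply.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A morphism from the moduli space of stable curves $\M_g$ to a projective
variety is given by a semiample divisor
\[
D=a\lambda-\sum_{i=0}^{\lfloor g/2\rfloor}b_i\delta_i .
\]
To classify these morphisms one must find the nef divisors and then decide
which of them are semiample. Gibney, Keel and Morrison \cite{GKM} reduced the
first problem to genus zero. Let $\M_{0,g}\to\M_g$ be the \emph{flag map},
which attaches a fixed curve of genus one at each marked point. They proved
that $D$ is nef exactly when it is nonnegative on the one-dimensional strata
and its pull-back $D|_{\M_{0,g}}$ is nef \cite[(0.3)]{GKM}. They also asked
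for all contractions of $\M_g$, and raised the conjecture that every face of
the Mori cone is contractible. This paper concerns the second problem.

The difficulty lies in characteristic zero. In positive characteristic,
semiampleness of a nef divisor can be tested on its exceptional locus
\cite{Keel}. In characteristic zero that test fails, already on spaces of
pointed curves. Keel showed that $\psi$ is nef but not semiample on $\M_{g,1}$
for $g\ge3$. Choi \cite{Choi} found many further examples, as well as an
extremal ray of $\M_{3,n}$ that cannot be contracted. The basepoint-free
theorem handles adjoint divisors of Kawamata log terminal pairs, but it gives
no criterion for a general nef divisor on $\M_g$.

We show that, apart from the divisors with a vanishing boundary coefficient,
every obstruction comes from genus zero.

\begin{thm}\label{T:main}
Let $g\ge3$, and let $D=a\lambda-\sum b_i\delta_i$ be a nef
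$\mathbb Q$-divisor on $\M_g$ with $b_i\neq0$ for
$1\le i\le\lfloor g/2\rfloor$. Then $D$ is semiample if and only if
$D|_{\M_{0,g}}$ is semiample.
\end{thm}

No description of the nef cone is assumed. Moon and Swinarski have verified
the condition in genus zero for $g\le19$ \cite{MS}, and we obtain:

\begin{coro}\label{C:low}
For $3\le g\le19$, every nef divisor on $\M_g$ with $b_i\ne0$ for all $i\ge1$
is semiample. For $5\le g\le19$, every extremal ray of $\overline{NE}(\M_g)$
has a projective contraction. For $g=5,7,11$, every nef divisor is semiample,
so every face has a projective contraction.
\end{coro}

There are also consequences in every genus. The following are the semiample
versions of statements proved for nef divisors in \cite[\S6, (0.7),
(0.8)]{GKM}.

\begin{coro}\label{C:all}
Let $g\ge3$.
\begin{enumerate}
\item The divisor $10\lambda-\delta_0-2\sum_{i\ge1}\delta_i$ is semiample.
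\item There is a birational morphism from $\M_g$ to a projective variety that
contracts the flag locus to a point.
\item Every $S_g$-invariant semiample $\mathbb Q$-divisor on $\M_{0,g}$ is the
pull-back of a semiample $\mathbb Q$-divisor on $\M_g$.
\end{enumerate}
\end{coro}

Which divisors are left out? If $D$ is nef and $b_i=0$ for some $i\ge1$, then
$b_j$, for $j\ge1$, depends only on $j$ modulo $d=\gcd(i,g)$. The excluded
divisors therefore lie on one face of dimension at most $\lfloor d/2\rfloor+2$
for each proper divisor $d$ of $g$, in a cone of dimension
$\lfloor g/2\rfloor+2$. We do not prove the theorem on these faces. For $g$
prime there is only one, spanned by $\lambda$ and $12\lambda-\delta_0$.

The proof contracts the curves of degree zero by hand. In \S\ref{S:review} we
cut a stable curve into pieces, in a way that is constant along every family
of degree zero. The only difficult pieces are modelled on trees of curves of
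genus at most one. In \S\ref{S:series} we construct sections near such trees
by averaging sections from genus zero over a Kleinian group. In
\S\ref{S:contract} we reassemble the pieces. The point there is that a nowhere
vanishing section on a piece determines a local coordinate at each of its
marked points.

Several ingredients come from earlier work. The numerical analysis in
\S\ref{S:review} follows \cite{GKM}. Recording the coefficients of a symmetric
divisor as a function on a cyclic group is Fedorchuk's point of view
\cite{Fed}. The uniformization is due to Koebe and Maskit \cite{Maskit}, and
describing Kleinian groups by plumbing parameters is classical; see
\cite{Kra}. Shepherd-Barron \cite{SB} has studied the corresponding
semiampleness problem for the perfect cone compactification of $A_g$, and we
use his result for the last assertion of Corollary~\ref{C:low}.

We work over $\CC$; the results extend to any field of characteristic zero by
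base change. Divisor classes are taken on the moduli stacks. Equalities
between them hold in $\mathrm{Pic}\otimes\mathbb Q$, where on an analytic open
set we mean the analytic Picard group.

\section{Nef divisors and the boundary}\label{S:review}

One direction of Theorem~\ref{T:main} is clear. From now on $D$ is nef with
integer coefficients, $b_i\ne0$ for $i\ge1$, and $D|_{\M_{0,g}}$ is semiample.
A complete curve is \emph{null} if $D$ has degree zero on it. The \emph{null
class} of a point is the set of points joined to it by chains of null curves.

\subsection{Weights}
Define $f:\ZZ/g\to\ZZ$ by $f(0)=0$ and $f(\pm i)=b_i$ for
$1\le i\le\lfloor g/2\rfloor$. By \cite[(2.1)]{GKM} and our hypothesis,
\begin{equation}\label{E:ineq}
\begin{gathered}
\alpha:=a-12b_0+b_1\ge0,\qquad 0<f(i)\le2b_0\quad(i\ne0),\\
f(i+j)\le f(i)+f(j).
\end{gathered}
\end{equation}
The \emph{weight} $b(e)$ of a node $e$ is $b_0$ if $e$ is nonseparating, and
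$f(i)$ if $e$ cuts off a subcurve of genus $i$. All weights are positive.

Let $\Gamma$ be a stable graph of genus $g$. For a vertex $v$ of genus $h$
with set of half-edges (\emph{legs}) $N$, put $M_v=\M_{h,N}$. The gluing map
$\prod M_v\to\M_g$ pulls $D$ back to $\sum D_v$, where
\[
D_v=a\lambda+\sum_{i\in N}b(i)\psi_i-\sum_\Delta b(\Delta)\delta_\Delta .
\]
Here $\Delta$ runs over the boundary divisors of $M_v$, and all weights are
computed in the glued curve. Each $D_v$ is nef. The nonseparating legs at $v$
fall into \emph{groups} of size at least two: two legs are in the same group
if they are joined in $\Gamma\setminus v$.

Let $J$ be a set with $|J|\ge3$. Given positive integers
$(\gamma_j)_{j\in J}$ with sum $g$, and integers $w_j\ge f(\gamma_j)$, put
\begin{equation}\label{E:L}
L(\gamma,w)=\sum_j w_j\psi_j-\sum_{\{I,I^c\}}f(\gamma(I))\,\delta_I
\quad\text{on }\M_{0,J},
\end{equation}
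where $\gamma(I)=\sum_{j\in I}\gamma_j$. \emph{This class is semiample.}
Indeed, if $w_j=f(\gamma_j)$ for all $j$, it is the pull-back of
$D|_{\M_{0,g}}$ under a gluing map, and the classes $\psi_j$ are semiample
\cite{Kap}.

\subsection{Null curves}

\begin{prop}\label{P:vertex}
For each vertex $v$ there is a morphism $\rho_v$ from the interior of $M_v$ to
a projective variety, with the following properties.
\begin{enumerate}
\item $D_v$ is numerically trivial on the closure of each fibre of $\rho_v$.
\item If a subvariety $Z\subset\prod M_v$ meets the interior and
$\prod\rho_v$ is generically finite on $Z$, then $D$ is big on $Z$.
\item If $\rho_v$ is not quasi-finite, then $v$ has one of these types:
\begin{itemize}
\item[(R)] $h=0$ and all legs are separating.
\item[(E)] Either $h=1$ and all legs are separating, or $h=0$ and exactly two
legs are nonseparating. Unless $(h,|N|)=(1,1)$, every separating leg has
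weight less than $2b_0$.
\item[(Q)] $h=0$, $N$ consists of two groups of size two, and $D_v=0$.
\item[(B)] $h=1$, $N$ consists of one group of size two, and $b_1=2b_0$.
\end{itemize}
\end{enumerate}
\end{prop}

\begin{proof}
In each case we write $D_v=\sum\pi_j^*A_j+E$. Here the $\pi_j$ are morphisms
on $M_v$, the class $A_j$ is big on every subvariety meeting the image of the
interior, and $E$ is the sum of a nef class and an effective boundary divisor.
We take $\rho_v=(\pi_j)$. Assertion (2) follows by writing each $A_j$, on the
image of $Z$, as an ample class plus an effective one.

For $S\subset N$, let $\delta_S$ be the divisor where a rational component
carries exactly the legs $S$. Let $b(S)$ be the weight of its node, with
$b(\{i\})=b(i)$. For disjoint $S,T$ put
\[
d(S,T)=b(S)+b(T)-b(S\cup T),\qquad d_S=\sum_{i\in S}b(i)-b(S).
\]
At a trivalent rational vertex the number of nonseparating legs is $0$, $2$ or
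$3$, so \eqref{E:ineq} gives $d(S,T)\ge0$. Since
$d_{S\cup T}=d_S+d_T+d(S,T)$, the numbers $d_S$ are nonnegative and increase
with $S$. Nefness on a one-dimensional stratum gives
\begin{equation}\label{E:sub}
d(S\cup S',T)\le d(S,T)+d(S',T).
\end{equation}

\emph{Case $h\ge2$.} On a fibre of the map forgetting $i$, the degree of $D_v$
is $(2h-2)b(i)+\sum_{j\ne i}d_{\{i,j\}}>0$. So $D_v$ is nonzero and is not
pulled back along a forgetful map. By \cite[(0.9)]{GKM}, such a nef divisor is
big on every subvariety meeting the interior. Take $\rho_v$ to be the
inclusion.

\emph{Case $h=1$.} The relations $\delta_0=12\lambda$ and
$\psi_i=\lambda+\sum_{S\ni i}\delta_S$ give
\[
D_v=(\alpha+d_N)\lambda+\sum_{|S|\ge2}d_S\delta_S .
\]
Form the graph on $N$ whose edges are the pairs with $d_{\{i,j\}}>0$. For each
edge use the projection to $\M_{1,\{i,j\}}$ and a small multiple of
$\psi=\lambda+\delta_{\{i,j\}}$. This class is semiample and contracts only
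$\delta_{\{i,j\}}$, as one sees from the sections $\wp,\wp',g_2$. It pulls
back to $\lambda+\sum_{S\supset\{i,j\}}\delta_S$. If $\alpha+d_N>0$, use also
the $j$-invariant and a small multiple of $\lambda$.

If $N_l$ are the components of the graph, \eqref{E:sub} gives
$d_S=\sum_l d_{S\cap N_l}$. So $D_v-(\alpha+d_N)\lambda$ is a sum of
pull-backs from the spaces $\M_{1,N_l}$ with $|N_l|\ge2$, which proves (1). If
$|N|\ge2$ and the graph is connected, then $\rho_v$ is quasi-finite. A
nonseparating leg is adjacent to every other leg, except possibly its partner
in a group of size two. So if there are nonseparating legs, the graph is
disconnected only in type (B). If all legs are separating and the graph is
disconnected, then each $i$ has some $j$ with
$b(i)+b(j)=b(\{i,j\})\le2b_0$. This is type (E).

\emph{Case $h=0$, no nonseparating legs.} The class $D_v$ has the form
\eqref{E:L}. Use the morphism it defines.

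\emph{Case $h=0$, two nonseparating legs $p,q$.} The class $\psi_p+\psi_q$ is
the sum of the boundary divisors separating $p$ from $q$. For $i\ne p,q$, the
class $\psi_i$ is the sum of those separating $i$ from $\{p,q\}$. Thus
$D_v=\sum d_S\delta_S$, summed over $S\subset N\setminus\{p,q\}$. Argue as in
genus one, using the projections to $\M_{0,\{p,q,i,j\}}$.

\emph{Case $h=0$, at least three nonseparating legs.} Let $P$ consist of three
legs from one group or, if all groups have size two, of two groups. For
$i\notin P$ let $\pi_i$ be the projection to $\M_{0,P\cup\{i\}}$, and let
$A_i=b(i)\psi_i$. The class $\psi_i$ is basepoint free and embeds the interior
\cite{Kap}. Then
\[
D_v-\sum_{i\notin P}\pi_i^*A_i=\sum_{S\cap P=\emptyset}d_S\delta_S+
\Bigl(b_0\sum_{p\in P}\psi_p-\sum_{\Delta\text{ splits }P}
b(\Delta)\delta_\Delta\Bigr).
\]
Order $P$ cyclically, alternating the groups if there are two, and write
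$2\sum\psi_p$ as the sum of $\psi_p+\psi_q$ over consecutive pairs. In the
resulting expression for $\sum\psi_p$, each $\Delta$ splitting $P$ has
coefficient at least $1$. The coefficient is $2$ if the node of $\Delta$ is
separating in the glued curve. So the bracket is effective. If $N\ne P$, then
$\rho_v$ is injective. If $N=P$, then $M_v$ is a point or $\PP^1$, and on
$\PP^1$ the class $D_v$ is ample except in type (Q).
\end{proof}

\subsection{The skeleton of a stable curve}
A subcurve of a stable curve is \emph{special} if it comes from a point of
$M_v$, where $v$ has type (B), or has type (Q) and carries no loop. A vertex
of type (Q) with a loop gives a special subcurve of type (B). Call a component
\emph{free} if it is smooth and rational and all its nodes are separating. No
component of a special subcurve is free.

A reducible special subcurve has two components $u,u'$, and one of the
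following holds:
\begin{itemize}
\item[(i)] $u$ and $u'$ meet in a separating node of weight $2b_0$, and
neither has another separating node;
\item[(ii)] $u$ and $u'$ are trivalent rational vertices, and their complement
in the dual graph has three connected parts, each joining $u$ to $u'$. A part
may be a single edge.
\end{itemize}

\begin{lemma}\label{L:special}
Distinct special subcurves have no common component. If a subcurve $R'$ comes
from a point of $M_v$, with $v$ of type {\rm(R)} or {\rm(E)}, and shares a
component with a special subcurve $R$, then $R'\subset R$.
\end{lemma}

\begin{proof}
The dualizing sheaf has degree two on a special subcurve. So two distinct ones
with a common component have the form $u\cup u'$ and $u\cup u''$. If $u$ has a
separating node, both are in case (i), and $u'=u''$. Otherwise both are in
case (ii). Then $u''$ lies in one of the three parts for $(u,u')$, and the
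other two edges at $u$ are joined through $u'$. This contradicts (ii) for
$(u,u'')$.

Let $u$ be a common component of $R$ and $R'$. It is not free, so $v$ has type
(E). Hence $u$ has at most two nonseparating branches, and none if its
geometric genus is one. For a component of $R$ this happens only in case (i).
A separating node on $u$ which is internal to $R'$ leads to a free component.
So $u\cap u'$ is a leg of $v$, of weight $2b_0$. This forces
$(h,|N|)=(1,1)$, and $R'=u$.
\end{proof}

Call a vertex \emph{soft} if it has genus zero and at most two nonseparating
legs, or genus one and none. Starting with the dual graph of $C$, first
contract each special subcurve to a vertex. Then contract every edge both of
whose ends are soft. The result is the \emph{skeleton} of $C$. Its vertices
are the special subcurves, the connected unions of the remaining soft
components (\emph{soft pieces}), and the normalizations of the other
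components. For a vertex of the last kind, $\rho_v$ is quasi-finite.

\begin{prop}\label{P:class}
Let $\Gamma$ be the skeleton of $C$, let $(x_v)\in\prod M_v$ be the
corresponding point, and let $F_v\subset M_v$ be the null class of $x_v$ for
$D_v$. Then the null class of $C$ is the image of $F=\prod F_v$. At every
point of $F$, the glued curve has skeleton $\Gamma$, with its given
decomposition.
\end{prop}

\begin{proof}
It suffices to show that the skeleton is constant along a null curve. Lift the
curve to the product associated with its generic dual graph. By
Proposition~\ref{P:vertex}, only vertices of the four listed types can move.
By Lemma~\ref{L:special}, every special subcurve of a degenerate fibre is the
limit of a special subcurve of the generic fibre, and such limits are always
special. The moving vertices outside the special subcurves have type (R) or
(E). They are soft, and they degenerate to connected unions of soft
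components.
\end{proof}

\section{Constructing sections along trees of genus one curves}
\label{S:series}

\subsection{Statement and sketch of the construction}
Let $v$ be a vertex of genus $k$ all of whose legs are separating. Let $c_i$
be the genus attached at the leg $i\in N$, so that $k+\sum c_i=g$. Choose
integers $w_i\ge f(c_i)$, and put
\[
L=D_v+\sum_{i\in N}(w_i-f(c_i))\psi_i\quad\text{on }\M_{k,N}.
\]
The \emph{blocks} of a curve are the connected components of its normalization
at the separating nodes. Let $K\subset\M_{k,N}$ be the closed locus where all
blocks have arithmetic genus at most one.

\begin{prop}\label{P:series}
On some analytic neighbourhood of $K$, the set $K$ is the common zero locus of
finitely many holomorphic functions, and a positive multiple of $L$ is
generated by holomorphic sections.
\end{prop}

For $k=0$ this is the semiampleness of \eqref{E:L}, so assume $k\ge1$. A
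smooth curve near $K$ is uniformized by a free product of $k$ lattices acting
on $\PP^1$. Marked points lift to points of $\PP^1$, and blocks of genus one
give parabolic fixed points. We evaluate a section of \eqref{E:L} on such
points and sum over all lifts. For $k=1$ and two marked points, the result is
the classical series $\sum_{\omega\in\Lambda}(u_1-u_2+\omega)^{-n}$.

It is enough to construct compatible germs at the points of the compact set
$K$. We may also pass to the finite covering on which the $k$ blocks of genus
one are labelled, since sections and functions descend by norms and elementary
symmetric functions. These $k$ blocks and the marked points are the
\emph{terminals}. Put $c_\beta=1$ for each such block $\beta$. The weight of a
separating node is then $f(c(S))$, where $S$ is the set of terminals on one
side of it.

\subsection{Uniformization}\label{SS:unif}
Fix $x\in K$, and let its blocks vary in small open subsets of their moduli
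spaces. On each block of genus one choose a generator $du$ of the dualizing
sheaf. At each branch of a separating node choose a coordinate $\zeta$: a
M\"obius coordinate on a rational block, and $\int du$ on a block of genus
one. Plumbing by $\zeta\zeta'=t_e$ gives a chart of $\M_{k,N}$ at $x$.

Suppose that the blocks are smooth. Write a block $\beta$ of genus one as
$\CC/\Lambda_\beta$, and complete $\CC$ to a sphere by adding a \emph{cusp}
$\infty$. The universal cover of the curve with all $t_e=0$ becomes a tree of
spheres $\mathfrak T$, on which $G=\Lambda_1*\dots*\Lambda_k$ acts. Its
\emph{special points} are the cusps and the lifts of the marked points.

When all $t_e$ are small and nonzero, the gluing maps are M\"obius
transformations. They identify all the spheres with a single $\PP^1$. By
Klein's combination theorem, $G$ becomes a Kleinian group which uniformizes
the plumbed curve $C$. The covering corresponds to the normal closure of the
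plumbing loops in $\pi_1(C)$, and the parabolic elements are the nontrivial
elements of the conjugates of the $\Lambda_\beta$.

This is a Koebe group. The uniqueness theorem of Koebe and Maskit
\cite{Maskit} says that a conformal map between the invariant components of
two Koebe groups, which induces a type-preserving isomorphism of the groups,
is a M\"obius transformation. If $x'\in K$ lies in the chart at $x$, the two
sets of plumbing loops have the same normal closure, because a separating
simple loop on a sphere or torus with holes bounds a planar subsurface. So the
group and its special points are independent of the chart, up to M\"obius
transformations.

In particular the curves $\CC/\Lambda_\beta$ define holomorphic maps to
$\M_{1,1}$ near $K$. Let $\lambda_\beta$ be the pull-backs of $\lambda$. At a
cusp $z$ over $\beta$, the vector fields vanishing twice at $z$ are the
infinitesimal translations. This gives a canonical identification
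$T^*_z\PP^1=\lambda_\beta^{-1}$.

\begin{lemma}\label{L:hodge}
Near $K$ we have $\lambda=\sum\lambda_\beta$ and
$\delta_0=12\sum\lambda_\beta$.
\end{lemma}

\begin{proof}
The discriminant of the block $\beta$ vanishes simply along the branch of
$\delta_0$ given by each of its nodes. This proves the second formula.

We have $H_1(C,\ZZ)=G^{\rm ab}=\bigoplus\Lambda_\beta$. So the canonical
extension $\mathcal H$ of the local system $H^1(C)$ is the direct sum of the
corresponding bundles $\mathcal H_\beta$ pulled back from $\M_{1,1}$. The
classes $dx/y$ and $x\,dx/y$ of the Weierstrass model split
$\mathcal H_\beta$ as $\lambda_\beta\oplus\lambda_\beta^{-1}$. The Hodge
bundle is a subbundle of $\mathcal H$, and it equals $\bigoplus\lambda_\beta$
at the points of $K$. Its projection to $\bigoplus\lambda_\beta$ is therefore
an isomorphism near $K$.
\end{proof}

\subsection{Sections in genus zero}
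Write $\tau_{jl}=dz_j\,dz_l/(z_j-z_l)^2$. On $\M_{0,J}$ this is a section of
$\psi_j+\psi_l$, and its divisor is the sum of the boundary divisors
separating $j$ from $l$.

\begin{defn}
A \emph{datum} $(J,\gamma,w)$ consists of a set $J$ of at least two terminals,
positive integers $\gamma_j$ with sum $g$, and integers $w_j\ge f(\gamma_j)$.
If $|J|=2$ we require the two $w_j$ to be equal. If $|J|\ge3$ we require
$w_\beta=f(\gamma_\beta)$ for each block $\beta\in J$.
\end{defn}

To a partition $\{I,I^c\}$ of $J$ assign the number $W(I)=w_j$ if one part is
$\{j\}$, and $W(I)=f(\gamma(I))$ otherwise. Always $W(I)\ge f(\gamma(I))$, and
$W(I)>0$ unless the partition is trivial.

Let $|J|\ge3$, let $y\in\M_{0,J}$, and let $\beta\in J$ be a block. The other
special points on the component of $y$ carrying $\beta$ divide
$J\setminus\beta$ into sets $J_1,\dots,J_p$, with $p\ge2$. Subadditivity of
$f$ gives
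\begin{equation}\label{E:tight}
W(J_1)+\dots+W(J_p)\ge w_\beta .
\end{equation}
Let $Z\subset\M_{0,J}$ be the locus where equality holds for some block
$\beta$. Merging some of the sets cannot increase the left side, so $Z$ is a
closed union of strata.

An \emph{admissible section of degree $m$} is a section of $mL(\gamma,w)$ that
vanishes on $Z$. For $J=\{j,l\}$ we declare $\tau_{jl}^{mw_j}$ to be
admissible, and we regard it as nowhere vanishing. An admissible section is a
M\"obius invariant differential on configurations of points $z_j$, of weight
$mw_j$ in $z_j$.

\begin{lemma}\label{L:factor}
Let $(J,\gamma,w)$ be a datum with $|J|\ge3$, and let $y\in\M_{0,J}$. There
are data $(J^r,\gamma^r,w^r)$ with $J^r\subset J$, and admissible sections
$\varphi_r$ of a common degree $m$, such that:
\begin{enumerate}
\item $\sum_r\gamma^r\equiv\gamma\pmod g$ and $\sum_r w^r=w$, after extension
by zero;
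\item $\prod\varphi_r$, as a section of $mL(\gamma,w)$, is nonzero at $y$.
\end{enumerate}
It follows that each $\varphi_r$ is nonzero at the image of $y$, and that for
each node $I$ of $y$ we have $W^r(I)=f(\gamma^r(I))$ and
$\sum_rW^r(I)=f(\gamma(I))$.
\end{lemma}

\begin{proof}
The differential $\varphi_r$ vanishes along $\delta_I$ to order at least
$mW^r(I)$, where $W^r(I)$ refers to the induced partition of $J^r$. Under (1),
\[
\sum_rW^r(I)\ge\sum_rf(\gamma^r(I))\ge f(\gamma(I)).
\]
So the product is a section of $mL(\gamma,w)$, and the last assertion follows
from (2).

We use induction on $|J|$. Consider the fibre through $y$ of the contraction
defined by the semiample class $L(\gamma,w)$. If it misses $Z$, a single
admissible section will do.

Otherwise we may assume $y\in Z$, since a section vanishes either everywhere
or nowhere on this connected fibre. Choose $\beta$ with equality in
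\eqref{E:tight}. Then $W(J_s)=f(\gamma(J_s))$ for every $s$. On
$J_s\cup\{\beta\}$ define a datum by keeping the old values on $J_s$ and
putting
\[
\gamma_\beta=g-\gamma(J_s),\qquad w_\beta=f(\gamma(J_s)).
\]
These $p$ smaller data satisfy (1). Each node $I$ of $y$ induces a nontrivial
partition for exactly one of them, and there its weight is $f(\gamma(I))$.
Apply the induction hypothesis at the images of $y$, and multiply.
\end{proof}

The next estimate is the reason for requiring vanishing on $Z$.

\begin{lemma}\label{L:decay}
Let $\varphi$ be admissible, and fix $C>0$. Consider configurations of
distinct points $(z_j)_{j\in J}$, with a norm on each $T^*_{z_j}\PP^1$, such
that
\begin{enumerate}
\item $|\tau_{jl}|\le C$ for all $j\ne l$;
\item $|\tau_{il}\tau_{il'}/\tau_{ll'}|\le C$ for all distinct $i,l,l'$ with
$i$ a marked point.
\end{enumerate}
There are $C',\eta>0$ such that
$|\varphi|\le C'(\min|\tau_{jl}|)^\eta$ for all these configurations.
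\end{lemma}

\begin{proof}
We may assume $|J|\ge3$ and $\varphi\neq0$. By compactness it suffices to work
near one point $y\in\M_{0,J}$. For each node $I$ of $y$, let $e^{-\ell_I}\le1$
be the absolute value of a local equation of $\delta_I$. Let $e^{-\ell_j}$ be
the norm of a fixed local frame of $\psi_j$. Up to a bounded error,
$-\log|\tau_{jl}|$ is the sum $\ell(j,l)$ of these numbers along the path from
$j$ to $l$ in the dual tree of $y$, including the two legs.

After adding a constant to the $\ell_j$, our hypotheses place $\ell$ in the
closed cone
\[
\ell_I\ge0,\qquad \ell(j,l)\ge0,\qquad \ell_i\ge0\text{ for marked points }i.
\]
The ideal of $Z$ is generated by monomials in the local equations. Let
$\theta(\ell)\ge0$ be the minimum of the corresponding linear forms. It is
positive when the stratum with nodes $\{I:\ell_I>0\}$ lies in $Z$. Up to a
bounded error,
\[
-\log|\varphi|\ \ge\ \Theta(\ell):=
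m\Bigl(\sum_j w_j\ell_j+\sum_I W(I)\ell_I\Bigr)+\theta(\ell).
\]
Since $\Theta$ is continuous and homogeneous of degree one, it suffices to
show that it is positive at every nonzero point of the cone.

Make the tree metric, giving the leg $j$ length $\max(\ell_j,0)$. For each
block $\beta$ with $\ell_\beta<0$, let $B_\beta$ be the open ball of radius
$-\ell_\beta$ about the vertex carrying $\beta$. Since $\ell(j,l)\ge0$, these
balls are disjoint, and $B_\beta$ contains the end of no other leg. For almost
every $s<-\ell_\beta$, the points at distance $s$ from the centre of $B_\beta$
lie on edges which partition $J\setminus\beta$. The weights $W$ of these edges
add up to at least $w_\beta$. Hence the integral of $W$ over $B_\beta$ is at
least $-w_\beta\ell_\beta$.

Thus the bracket in $\Theta$ is nonnegative. If it is zero and $\ell\ne0$,
then some $\ell_\beta$ is negative, and the weights add up to exactly
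$w_\beta$ for small $s$. The stratum $\{I:\ell_I>0\}$ then lies in $Z$, so
$\theta(\ell)>0$.
\end{proof}

\subsection{The Poincar\'e series}
Let $\varphi$ be admissible of degree $m$ for $(J,\gamma,w)$. For smooth
curves near $K$ put
\[
\Phi=\sum\varphi\bigl((z_j)_{j\in J}\bigr),
\]
where the sum is over the $G$-orbits of tuples of special points with $z_j$
lying over $j$.

The \emph{branches} of $x\in K$ are the connected parts that remain when the
blocks of genus one are removed from the tree of blocks of $x$, legs included.
The ends of a branch are terminals. A branch with at least three ends
determines a stable pointed curve of genus zero. For a separating node $e$,
let $\gamma(e)$ be the sum of the $\gamma_j$ on one side of $e$, and let
$W(e)$ be the weight of the induced partition of $J$.

\begin{lemma}\label{L:series}
After replacing $\varphi$ by a sufficiently high power, $\Phi$ extends to a
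holomorphic section of
$m(\sum_{i\in J\cap N}w_i\psi_i-\sum_{\beta\in J}w_\beta\lambda_\beta)$ near
$K$, with the following properties at each $x\in K$.
\begin{enumerate}
\item In the chart at $x$, the section $\Phi$ is divisible by
$\prod_e t_e^{mf(\gamma(e))}$.
\item Suppose that $J$ consists of ends of one branch $T$ of $x$, that
$W(e)=f(\gamma(e))$ for all $e$, and that $\varphi$ is nonzero at the point
determined by $T$. Then the quotient is nonzero at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Convergence.} Work in the chart at $x$. Use a spherical metric on the
rational spheres of $\mathfrak T$ and the metric $|du|$ on the others. At a
cusp, give $d(1/u)$ norm one. This defines $G$-invariant norms at the special
points, comparable to those given by frames of $\psi_i$ and
$\lambda_\beta^{-1}$ on the chart.

There is an $\epsilon>0$, independent of the point of the chart, such that on
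each sphere the $\epsilon$-discs about the nodes and marked points are
disjoint. For small $t_e$, each gluing map sends the exterior of one such disc
into the corresponding disc on the next sphere, and it is a contraction there.
Fix a special point $z$, and a M\"obius coordinate $u$ with $u(z)=\infty$ and
$|d(1/u)|=1$ at $z$. Following paths in $\mathfrak T$, we find, with uniform
constants:
\begin{itemize}
\item every other special point $z'$ satisfies
$|\tau(z,z')|=|du|_{z'}\le C$;
\item if $z$ lies over a marked point, all other special points lie in one
disc of radius $C$;
\item if $z$ is a cusp, they lie in at most $C$ such discs modulo the
stabilizer of $z$.
\end{itemize}
These imply the hypotheses of Lemma~\ref{L:decay}, because
$|\tau_{il}\tau_{il'}/\tau_{ll'}|=|u_l-u_{l'}|^2$ when $z=z_i$.

Now count the orbits of tuples with all $|\tau_{jl}|\ge1/R$. Fix $z_1=\infty$.
Two special points at which $|du|\ge1/R$ are at distance at least a constant
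times $1/R$, since the value of $\tau$ on them is bounded. So there are
$O(R^2)$ choices for $z_2$ modulo the stabilizer of $z_1$. Each further $z_j$
is within distance $O(R^{1/2})$ of $z_2$, which leaves $O(R^3)$ choices. The
count is thus polynomial in $R$.

By Lemma~\ref{L:decay}, $\sum|\varphi|^n$ is uniformly bounded for large $n$.
Finitely many charts cover $K$, so one $n$ serves for all of them. Replace
$\varphi$ by $\varphi^n$. Then $\Phi$ is holomorphic and bounded on the locus
of smooth curves, and it extends by Riemann's theorem. It is independent of
the chart by \S\ref{SS:unif}.

\emph{Order of vanishing.} We may compute where the blocks are smooth. A tuple
spans a finite subtree $\widetilde T\subset\mathfrak T$, and its configuration
in $\PP^1$ is obtained by plumbing the spheres of $\widetilde T$. The
corresponding term of $\Phi$ is therefore
\begin{equation}\label{E:term}
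H\cdot\prod_e\ \prod_{\tilde e\subset\widetilde T\text{ over }e}
t_e^{\,mW(\tilde e)} .
\end{equation}
Here $H$ is holomorphic, and at $t=0$ it is a nonzero multiple of the value of
$\varphi$ at the stabilization of $\widetilde T$.

Orient all lifts of $e$ towards the same side of $e$. Since
$\gamma(J)\equiv0$, we have
$\sum_{\tilde e}\gamma(\tilde e)\equiv\gamma(e)\pmod g$. Hence
\begin{equation}\label{E:order}
\sum_{\tilde e\subset\widetilde T\text{ over }e}W(\tilde e)\ge f(\gamma(e)).
\end{equation}
The series converges locally uniformly, so (1) follows.

\emph{Leading term.} In the situation of (2), a term contributes to the
quotient at $t=0$ only if \eqref{E:order} is an equality for every $e$. Then
$\widetilde T$ lies over the part of $T$ spanned by $J$, because
$W(\tilde e)>0$.

Let $\beta\in J$ be a block, joined to $T$ by a node $e$. All edges of
$\widetilde T$ at spheres over $\beta$ are lifts of $e$. Those at the sphere
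carrying $z_\beta$ already have total weight at least
$f(\gamma_\beta)=f(\gamma(e))$. So there are no others, and their total weight
is exactly $f(\gamma_\beta)$. If there are two or more of them, the
stabilization of $\widetilde T$ lies in $Z$, and the term contributes zero.

What remains is the case where every sphere over a block is a leaf of
$\widetilde T$, so that the tuple lies in a single lift of $T$. There is
exactly one such orbit. This is also true when $T$ is just a marked point on a
block. The contribution of this orbit is nonzero and, in the frames given by
$du$, depends only on the rational blocks. By continuity the quotient is
nonzero at $x$, even if $x$ has singular blocks.
\end{proof}

\subsection{Proof of Proposition~\ref{P:series}}
Fix $x\in K$. Each branch $T$ gives a datum on its set of ends. Let $\gamma_j$
be the sum of the numbers $c$ over the terminals at or beyond the end $j$. A
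marked point keeps its weight $w_i$. A block gets the weight
$f(\gamma_\beta)$, except when $T$ is a marked point $i$ lying on that block,
in which case it gets $w_i$.

Apply Lemma~\ref{L:factor} to each branch with at least three ends, and use a
power of $\tau$ for the others. Raise all these sections to a common large
degree $m$, and let $\Psi$ be the product of their Poincar\'e series.

The branches at a block $\beta$ lead to sets of terminals on which the numbers
$c$ add up to $g-1$ in total. So the numbers $\gamma_\beta$ add up to $1$
modulo $g$, and the total weight $\bar w_\beta$ at $\beta$ is at least
$f(g-1)=b_1$. Thus the sum of all our vectors $\gamma^r$ is congruent to $c$.
By Lemma~\ref{L:series}(1) and subadditivity, $\Psi$ is a section of $mL_0$
near all of $K$, where
\[
L_0=\sum_i w_i\psi_i-\sum_\beta\bar w_\beta\lambda_\beta
-\sum_{\Delta\text{ separating}}b(\Delta)\delta_\Delta .
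\]
By Lemmas~\ref{L:factor} and \ref{L:series}(2), it is nonzero at $x$.
Lemma~\ref{L:hodge} gives
\[
L-L_0=\sum_\beta(a-12b_0+\bar w_\beta)\lambda_\beta ,
\]
and the coefficients are at least $\alpha\ge0$. Multiplying a power of $\Psi$
by modular forms, we obtain a section of a multiple of $L$ which is nonzero at
$x$. Finitely many such sections suffice, since $K$ is compact.

Next let $\beta,\beta'$ be two blocks which are ends of a common branch of
$x$. Take $J=\{\beta,\beta'\}$, $\gamma=(1,g-1)$ and $w=(b_1,b_1)$. A power of
the series, multiplied by modular forms, is a function which vanishes on $K$.
Near $x$ it is a unit times a power of $\prod t_e$, the product being over the
path from $\beta$ to $\beta'$. Near $x$, these functions all vanish exactly
when any two blocks of genus one remain separated by a node, that is, on $K$.
If $k=1$, then $K$ is the whole space and no functions are needed. \qed

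\section{Contracting the null classes}\label{S:contract}

In this section we prove Theorem~\ref{T:main} and its corollaries. Keep the
notation of Proposition~\ref{P:class}. We shall show that each $F_v$ is
compact and has a neighbourhood on which:
\begin{itemize}
\item[(G1)] $F_v$ is the common zero locus of finitely many holomorphic
functions;
\item[(G2)] a positive multiple of $D_v$ has a nowhere vanishing section;
\item[(G3)] for each leg $i$, a positive multiple of $\psi_i$ is generated by
sections.
\end{itemize}

\subsection{Coordinates from sections}
Let $\pi:\mathcal C\to M_v$ be the universal curve, with sections $\sigma_i$,
and let $T_i$ be the tangent line bundle at the $i$-th marked point.

\begin{lemma}\label{L:coord}
Assume {\rm(G2)}. Over a neighbourhood of $F_v$ there is a holomorphic map
$\zeta_i$, from a neighbourhood of $\sigma_i$ to $T_i$, which vanishes on
$\sigma_i$ and has relative derivative the identity there.
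\end{lemma}

\begin{proof}
Let $s$ be a nowhere vanishing section of $mD_v$. Identify $\mathcal C$ with
$\M_{h,N\cup\{*\}}$, and let $\mu:\mathcal C\to M_v$ forget $i$ and rename $*$
as $i$. The maps $\mu$ and $\pi$ agree on $\sigma_i$. Near $\sigma_i$ and over
the interior of $M_v$, the quotient $\mu^*s/\pi^*s$ is a nowhere vanishing
section of
\[
(\omega_\pi\otimes\pi^*T_i)^{\otimes mb(i)},
\]
equal to $1$ on $\sigma_i$. It is meromorphic along the preimage of the
boundary.

Since $\pi$ is smooth along $\sigma_i$, this quotient is locally a unit times
a monomial in the equations of the boundary of $M_v$. Restriction to
$\sigma_i$ shows that the monomial is trivial. As $b(i)>0$, we may take the
root of order $mb(i)$ which equals $1$ on $\sigma_i$. Its integral from
$\sigma_i$ is $\zeta_i$.
\end{proof}

Suppose that (G2) holds at every vertex. Let $p:\mathcal N\to\prod M_v$ be the
total space of $\bigoplus T_i\otimes T_{i'}$, the sum being over the edges
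$e=\{i,i'\}$ of $\Gamma$. Plumbing by $\zeta_i\otimes\zeta_{i'}=t_e$ defines a
holomorphic map $P$ from a neighbourhood of $F\times0$ in $\mathcal N$ to the
moduli stack. It extends the gluing map and induces the identity on normal
bundles, so it is \'etale. The same construction applies to any subset of the
edges.

\begin{lemma}\label{L:linear}
$P^*D=p^*\sum D_v$.
\end{lemma}

\begin{proof}
The boundary pulls back to the boundary of $\prod M_v$ together with the
divisors $\{t_e=0\}$, which have class $-p^*(\psi_i+\psi_{i'})$. The weights
are preserved. So we only need to compare the Hodge classes.

Mumford's formula gives $K+\delta=13\lambda+\sum\psi_i-\delta$ on $\M_{h,N}$
\cite[Ch.~XIII]{ACG}. The log canonical class of $\mathcal N$ is the pull-back
of that of $\prod M_v$. Since $P$ is \'etale,
\[
P^*(13\lambda-\delta)=p^*\sum_v\Bigl(13\lambda_v+\sum_i\psi_i-\delta_v\Bigr)
=13\,p^*\sum_v\lambda_v-P^*\delta .
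\]
Hence $P^*\lambda=p^*\sum\lambda_v$.
\end{proof}

\subsection{Analysis of the pieces}

\begin{prop}\label{P:good}
Each $F_v$ is compact and satisfies {\rm(G1)}, {\rm(G2)} and {\rm(G3)}.
\end{prop}

\begin{proof}
If $v$ is neither special nor a soft piece, then $F_v$ is a point and the
assertions are clear. If $v$ is special, then $M_v$ is $\M_{0,4}$ or
$\M_{1,2}$, and $D_v$ is $0$ or $\alpha\lambda$. Both $D_v$ and the $\psi_i$
are then semiample.

Let $v$ be a soft piece. Its nonseparating legs are the ends of chains of
rational curves, and distinct chains are divided by separating nodes of the
piece. So every group has size two. The subcurve attached to a group has
positive genus, by stability. Replace this subcurve by a trivalent rational
component carrying a tail of the same genus, attached at a new point $q$. No
weight changes. The piece together with these rational components defines a
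vertex $v'$ all of whose legs are separating, and a finite gluing map
\[
\iota:M_v\to M_{v'},\qquad \iota^*D_{v'}=D_v .
\]
By Proposition~\ref{P:class}, the curves in $F_v$ have only soft components.
So $\iota(F_v)$ lies in the locus $K$ of \S\ref{S:series}.

Apply Proposition~\ref{P:series} to $D_{v'}$. Its sections map $\iota^{-1}(K)$
to a projective space, and $F_v$ is a connected component of a fibre. This
gives compactness, (G1) and (G2). For a separating leg $i$, apply the
proposition to $D_{v'}+\psi_i$ and divide by a power of the section in (G2).
This gives (G3) for $i$.

For the nonseparating legs, apply the proposition to
$L'=D_{v'}+\sum_q\psi_q$. Note that $\iota^*L'=D_v$. Let $F'\subset K$ be the
connected component of a fibre which contains $\iota(F_v)$. As above, $F'$ is
cut out by holomorphic functions. Each $\psi_q$ is nef, so it has degree zero
on every curve in $F'$. In genus zero or one, $\psi_q$ is positive on every
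curve meeting the interior, by the formulas in the proof of
Proposition~\ref{P:vertex}. So along a curve in $F'$ the component carrying
$q$ does not move. For a curve through a point of $\iota(F_v)$, this component
is trivalent, and both of its nodes persist.

Now plumb at these nodes, using (G2) and Lemma~\ref{L:coord}. We get an
\'etale map to $M_{v'}$ from a neighbourhood of $F_v\times0$ in
$\bigoplus T_i$, the sum being over the nonseparating legs. By the previous
paragraph, the preimage of $F'$ lies in the zero section near $F_v\times0$.
Given $y\in F_v$ and a nonseparating leg $i$, one of the functions defining
$F'$ is therefore not identically zero on the line $T_i|_y$. A nonzero Taylor
coefficient of that function along $T_i$ is a section of a positive multiple
of $\psi_i$, defined near $F_v$ and nonzero at $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We check the hypotheses of Proposition~\ref{P:criterion}. By
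Proposition~\ref{P:vertex}, $D$ is big. Take as leaves the images of the
closures of the irreducible components of the fibres of the maps
$\prod\rho_v$, for all stable graphs. They form a bounded family, and
hypothesis (a) is Proposition~\ref{P:vertex}(1) and (2).

For (b), consider $F\times0\subset\mathcal N$. The sections in (G3) give
sections of $m(\psi_i+\psi_{i'})$ for each edge, and these are functions on
$\mathcal N$. Together with the functions in (G1), they cut out $F\times0$. By
(G2) and Lemma~\ref{L:linear}, a multiple of $P^*D$ is trivial near
$F\times0$.

Let $H\subset\operatorname{Aut}\Gamma$ be the stabilizer of $F$. By averaging
the coordinates $\zeta_i$, we may assume that $P$ is $H$-invariant. An
isomorphism of curves preserves skeletons. So, by Proposition~\ref{P:class},
$[F/H]$ maps bijectively onto the null class, inducing isomorphisms of
automorphism groups. Since $P$ is \'etale and $F$ is compact, $P$ identifies a
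neighbourhood of $[F/H]$ with a neighbourhood of the null class. Taking
elementary symmetric functions and norms over $H$ gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:low}]
For $g\le19$, every $S_g$-invariant divisor on $\M_{0,g}$ which is nonnegative
on the one-dimensional strata is semiample \cite{MS}. This gives the first
assertion. With \cite[(0.3)]{GKM}, it also shows that the nef cone of $\M_g$
is rational polyhedral.

If a nef divisor has $f(i)=0$ for some $i\neq0$, subadditivity makes $f$
periodic modulo $d=\gcd(i,g)$. Such divisors span a space of dimension at most
$\lfloor d/2\rfloor+2$. For $g\ge5$ this is less than $\lfloor g/2\rfloor+1$,
the dimension of a facet. So a general rational point of each facet is
semiample, and it contracts exactly the dual extremal ray.

If $g$ is prime, the remaining nef divisors are nonnegative combinations of
$\lambda$ and $12\lambda-\delta_0$. The first is semiample. The Torelli map
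extends to the perfect cone compactification of $A_g$ \cite{AB}, and the
second is the pull-back of $12\lambda$ minus the boundary. That class is
semiample for $g\le11$ by the main theorem of \cite{SB}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:all}]
The divisor in (1) restricts to $2(\sum\psi_i-\delta)=2(K+\delta)$ on
$\M_{0,g}$, which is ample, and it satisfies \eqref{E:ineq}. So it is nef by
\cite[(0.3), (2.1)]{GKM}, and Theorem~\ref{T:main} applies.

For (2), take $b_i=i(g-i)$ for $i\ge1$, $b_0>g^2/8$ and $a>12b_0$. The
resulting divisor $D_0$ is trivial on $\M_{0,g}$ and positive on all the other
types of one-dimensional strata. So it is nef and semiample, and it is big by
Proposition~\ref{P:vertex}.

For (3), the restrictions of the $\delta_i$ span the invariant divisor classes
on $\M_{0,g}$. Lift the given class to $\M_g$, add a large multiple of $D_0$,
and argue as before.
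\end{proof}

\appendix
\section{A local criterion for semiampleness}

Let $X$ be a normal complex projective variety, and let $L$ be a nef and big
$\mathbb Q$-Cartier divisor on $X$. Null curves and null classes are defined
as in \S\ref{S:review}.

\begin{prop}\label{P:criterion}
Assume the following.
\begin{itemize}
\item[(a)] There is a bounded family of subvarieties, called leaves, on which
$L$ is numerically trivial. If $L$ is not big on a subvariety $Z$, then a
general point of $Z$ lies on a curve contained in both $Z$ and a leaf.
\item[(b)] Each null class is compact. It has an analytic neighbourhood on
which it is the common zero locus of finitely many holomorphic functions, and
on which a positive multiple of $L$ is trivial.
\end{itemize}
Then $L$ is semiample.
\end{prop}

\begin{proof}
Let $F$ be a null class. The functions in (b) define a map $\phi$ with compact
fibre $F=\phi^{-1}(0)$. After shrinking, we may assume that $\phi:U\to V$ is
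proper, where $V$ is a ball.

We claim that, for a smaller ball $V'$, every leaf meeting
$U'=\phi^{-1}(V')$ is contained in $U$. If not, boundedness gives a sequence
of leaves converging to a connected cycle which meets both $F$ and
$X\setminus U$. As $L$ is nef, it is numerically trivial on each component of
this cycle. So the cycle lies in $F$, a contradiction.

The map $\phi$ is constant on a leaf contained in $U$. By (a), every null
curve lies in a leaf. Conversely, the fibres of $\phi$ are projective, and $L$
is numerically trivial on them. Hence $U'$ is a union of null classes, and
these are the connected components of the fibres of $\phi$.

The Stein factorizations of these maps therefore glue to a proper holomorphic
map $X\to Y$, whose fibres are the null classes. The space $Y$ is Hausdorff,
since each class has a basis of neighbourhoods which are unions of classes. By
(b) and compactness, a multiple of $L$ is the pull-back of a line bundle $A$
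on $Y$. Since $L$ is big, $X\to Y$ is bimeromorphic. So $Y$ is Moishezon, and
hence a proper algebraic space \cite{Artin}.

Given a subvariety $W\subset Y$ of positive dimension, choose a subvariety
$Z\subset X$ which maps onto $W$ with finite general fibre. By (a), $L$ is big
on $Z$, so $A^{\dim W}\cdot W>0$. The Nakai--Moishezon criterion for proper
algebraic spaces \cite[Theorem 3.11]{Kollar} shows that $A$ is ample.
\end{proof}

\end{document}
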